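\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ii}{\mathbf i}
\newcommand{\YY}{\mathbb Y}
\newcommand{\DD}{\mathbb D}
\newcommand{\Al}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
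\newcommand{\bxi}{{\boldsymbol\xi}}
\newcommand{\iT}{{}^{\iota}T}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\ot}{\otimes}

\begin{document}

\title[]{The trigonometric boundary Casimir connection and affine $\iota$quantum Weyl groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every split symmetric pair $\fk\subset\g$ a flat trigonometric connection with coefficients in the twisted Yangian. We prove that its monodromy is the $\iota$quantum Weyl group action of the affine $\iota$quantum group. This holds for every simple $\g$, every finite-dimensional integrable module and every non-rational value of the parameter, and it answers a question of Bodish and Motorin. For generic tensor products of fundamental modules we identify the quantum module explicitly. Over formal power series we also prove a converse: every integrable module of finite rank over the affine $\iota$quantum group comes from a two-boundary version of the connection.
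\end{abstract}

\maketitle

\section{Introduction}

The Kohno--Drinfeld theorem computes the monodromy of the KZ connection by $R$-matrices. Toledano Laredo proved the parallel statement that the Casimir connection of a simple Lie algebra $\g$ has the quantum Weyl group as its monodromy \cite{TL1}. He also defined a trigonometric Casimir connection, with coefficients in the Yangian, and conjectured that its monodromy comes from the quantum loop algebra \cite{TL2}. Gautam and Toledano Laredo confirmed this for tensor products of evaluation modules of $\fsl_2$ \cite{GTL2}.

Let $\fk\subset\g$ be the fixed subalgebra of the Chevalley involution, with its basis $B_\alpha=E_{-\alpha}-E_\alpha$. Bodish and Kalmykov introduced the \emph{boundary Casimir connection}
\begin{equation}\label{eq:rat}
d-h\sum_{\alpha\in\Phi_+}\frac{d\alpha}{\alpha}B_\alpha^2
\end{equation}
in \cite{BK}. They conjectured that its monodromy is given by the $\iota$quantum Weyl group of Wang and Zhang \cite{WZ}. Bodish and Motorin proved this for $\mathfrak{so}_m\subset\fsl_m$ by Howe duality \cite{BM}, and they raised the affine problem.

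\begin{question}[{\cite[Question 1.8]{BM}}]\label{q:main}
Does \eqref{eq:rat} have a trigonometric version, built from the twisted Yangian, whose monodromy is the $\iota$quantum Weyl group of the affine $\iota$quantum group $U^\iota\subset U_q(\widehat\g)$?
\end{question}

\subsection{Results}

We answer Question \ref{q:main} for every simple $\g$. Write $\g=\fk\oplus\fp$ for the eigenspace decomposition of the involution, so that $\h\subset\fp$. The twisted Yangian $Y^\iota$ is generated by $\fk$ and by elements $J^\iota(x)$, $x\in\fp$. Our connection on $\h$ is
\begin{equation}\label{eq:one}
d-J^\iota(dx)-\pi h\sum_{\alpha\in\Phi_+}\cot(\pi\alpha)\,B_\alpha^2\,d\alpha .
\end{equation}
It is a special case of a connection $\nabla$ with coefficients in $\YY=Y^\iota\ot Y^\iota$, see Definition \ref{def:conn}. The two factors correspond to the two fixed points of $t\mapsto t^{-1}$, and both are needed to reach all $U^\iota$-modules.

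\begin{theorem}\label{thm:main}
Let $\g$ be simple and let $q=e^{2\pi\ii h}$, where $\ii=\sqrt{-1}$.
\begin{enumerate}
\item The connection $\nabla$ is flat and equivariant for the affine braid group.
\item Let $h\in\C\setminus\Q$ and let $M$ be a finite-dimensional integrable $\YY$-module. The space $\Gamma(M)$ of flat sections over the fundamental alcove is naturally an integrable $U^\iota$-module. The monodromy of $\nabla$ is the action of the $\iota$quantum Weyl group on $\Gamma(M)$.
\item Let $V_i$ and $\cV_i$ be the fundamental modules of the Yangian and of the quantum loop algebra. For all $h\in\C\setminus\Q$ and $\xi_1,\dots,\xi_r\in\C$, the $U^\iota$-modules
\[
\Gamma\big(V_{i_1}(\xi_1)\ot\dots\ot V_{i_r}(\xi_r)\big)\quad\text{and}\quad \cV_{i_1}(e^{\xi_1})\ot\dots\ot\cV_{i_r}(e^{\xi_r})
\]
have the same composition factors. They are isomorphic for generic $(h,\xi_1,\dots,\xi_r)$.
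\item Part (2) also holds over $\C[[h]]$. There $\Gamma$ is an equivalence from an explicit category of $\YY$-modules onto the category of all $U^\iota$-modules that are finitely generated over $\C[[h]]$. In particular, the $\iota$quantum Weyl group action on any integrable such module is a monodromy representation of $\nabla$.
\end{enumerate}
\end{theorem}

The precise statements are Theorems \ref{thm:flat}, \ref{thm:monodromy}, \ref{thm:explicit} and \ref{thm:converse}.

The proof uses no Howe duality. The residue of $\nabla$ along the $i$-th wall of the alcove is a multiple of $n_i^2$, for an element $n_i$ with integer eigenvalues. This element extends from the wall to an operator $N_i$ on flat sections, and we let the $i$-th generator of $U^\iota$ act by the quantum number $[N_i]_{q_i}$. The monodromy formula then becomes a local computation. The main work is to prove the $\iota$Serre relations and to identify the resulting module.

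Several ideas are borrowed. In Section \ref{sec:ranktwo} we split off a tensor factor by means of an irregular singularity. This technique is due to Toledano Laredo \cite{TL1}, and Xu applied it to the reflection equation \cite{Xu}. Reading the $\iota$Serre relations as a band condition on eigenspaces is familiar from tridiagonal pairs \cite{Te}. The completions in Section \ref{sec:converse} are modelled on Gautam and Toledano Laredo's comparison of Yangians with quantum loop algebras \cite{GTL1}, and on Cherednik's use of monodromy for affine Hecke algebras \cite{Ch}. Lu, Wang and Zhang proved that $U^\iota$ degenerates to the twisted Yangian \cite{LWZ}. A related system of differential equations, compatible with a boundary qKZ equation, was found by Takeyama \cite{Ta}.

\subsection{Further directions}

We treat only split pairs, and the equivalence in Theorem \ref{thm:main}(4) is proved only over $\C[[h]]$.

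\begin{question}
For fixed $h\in\C\setminus\Q$, does every finite-dimensional integrable $U^\iota$-module have the form $\Gamma(M)$?
\end{question}

\begin{question}
Bodish and Motorin expect a realization of \eqref{eq:one} in enumerative geometry. What would the second factor of $\YY$ mean there?
\end{question}

\subsection*{Structure of the paper}
Section \ref{sec:conn} constructs the connection. Section \ref{sec:wall} recalls $\iota$quantum groups and defines the operators $N_i$. Section \ref{sec:ranktwo} studies them for \eqref{eq:rat} in rank two, and Section \ref{sec:monodromy} deduces the monodromy theorem. Section \ref{sec:converse} proves the converse, and Section \ref{sec:tensor} treats tensor products. Three computations are placed in Appendix \ref{app}.

\section{Trigonometric boundary Casimir connection}\label{sec:conn}

\subsection{Lie algebras and affine roots}

Let $\g$ be a simple complex Lie algebra with Cartan subalgebra $\h$, roots $\Phi\supset\Phi_+$ and simple roots $\alpha_1,\dots,\alpha_\ell$. Normalize the invariant form so that $d_\alpha:=(\alpha,\alpha)/2$ is $1$ for short roots. Choose a Chevalley basis on which the Chevalley involution acts by $\theta(x_\alpha)=-x_{-\alpha}$. Its eigenspaces satisfy $[\fk,\fp]=\fp$ and $[\fp,\fp]=\fk$. Put
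\[
E_\alpha=\sqrt{d_\alpha}\,x_\alpha,\quad B_\alpha=E_{-\alpha}-E_\alpha,\quad \kappa_\alpha=E_\alpha E_{-\alpha}+E_{-\alpha}E_\alpha,\quad n_\alpha=\ii(x_{-\alpha}-x_\alpha).
\]
Thus $B_\alpha^2=E_\alpha^2+E_{-\alpha}^2-\kappa_\alpha=-d_\alpha n_\alpha^2$. The Casimir element of $\fk$ is $C_\fk=-\frac12\sum_{\alpha>0}B_\alpha^2$.

An \emph{affine root} is a function $a=\alpha+k$ on $\h$, with $\alpha\in\Phi$ and $k\in\Z$. Its zero set is a \emph{wall}, and $s_a$ is the reflection in this wall. The simple affine roots are $a_i=\alpha_i$ for $i\ge1$ and $a_0=\alpha_0+1$, where $-\alpha_0$ is the highest root. They bound the open alcove $\Al\subset\h_\R$. We write $s_i=s_{a_i}$ and $d_i=d_{\alpha_i}$, and $(a_{ij})$ is the affine Cartan matrix. Set $x_a=x_\alpha t^k\in\g[t^{\pm1}]$, $e_i=x_{a_i}$ and $f_i=x_{-a_i}$. We use the Lie algebras
\[
\fo=\{f\in\g[t^{\pm1}]\mid f(t^{-1})=\theta f(t)\},\qquad \fc=\{f\in\g[u]\mid f(-u)=\theta f(u)\}.
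\]
Evaluation at $t=1$ and $t=-1$ maps $\fo$ to $\fk\oplus\fk$. We mark the two summands by $'$ and $''$. The image of $\ii(x_{-a}-x_a)$ is
\[
n_a:=n_\alpha'+(-1)^kn_\alpha'',
\]
and we write $n_i=n_{a_i}$.

\subsection{Twisted Yangians}

Let $Y$ be the Yangian of $\g$ over $\C[h]$, with deformation parameter $\hbar=4\pi\ii h$. We use the following standard facts, see \cite{Dr,GRW} and \cite[\S2]{GTL1}.
\begin{itemize}
\item $Y$ is a graded Hopf algebra, free over $\C[h]$, with $\deg h=1$. It is generated by $\g$ in degree $0$ and a copy $J(\g)$ of the adjoint representation in degree $1$. We have $Y/hY=U(\g[u])$, with $J(x)\mapsto xu$.
\item $\Delta J(x)=J(x)\ot1+1\ot J(x)+\frac\hbar2[x\ot1,\Omega]$, where $\Omega$ is the Casimir tensor.
\item For $\xi\in\C$ there is an automorphism $\mathrm{sh}_\xi$ that fixes $\g$ and sends $J(x)$ to $J(x)+\xi x$. We write $V(\xi)=\mathrm{sh}_\xi^*V$.
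\item The elements $T(x)=J(x)-\frac\hbar4\sum_{\alpha>0}\alpha(x)\kappa_\alpha$, $x\in\h$, commute. The assignment $x_{\pm\alpha}\mapsto x_{\pm\alpha_1}$, $T(\alpha^\vee)\mapsto T(\alpha_1^\vee)$ embeds $Y(\fsl_2)$ in $Y(\fsl_3)$.
\end{itemize}

\begin{definition}[\cite{Ma,BR}]
The \emph{twisted Yangian} $Y^\iota\subset Y$ is the $\C[h]$-subalgebra generated by $\fk$ and the elements $J^\iota(x)=J(x)-\frac\hbar4[x,C_\fk]$, $x\in\fp$.
\end{definition}

The map $J^\iota$ is $\fk$-equivariant, and $\Delta(Y^\iota)\subset Y^\iota\ot Y$. Put $\YY=Y^\iota\ot_{\C[h]}Y^\iota$. A $Y^\iota$-module is a $\YY$-module on which the second factor acts by the counit. We tensor $\YY$-modules with $Y$-modules using the coproduct of the first factor. A hat denotes completion with respect to the grading.

For $x\in\h$ we have $[x,C_\fk]=-\sum_{\alpha>0}\alpha(x)(E_\alpha^2-E_{-\alpha}^2)$, and therefore
\begin{equation}\label{eq:H}
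H(x):=J^\iota(x)+\frac\hbar4\sum_{\alpha>0}\alpha(x)B_\alpha^2=T(x)+\frac\hbar2\sum_{\alpha>0}\alpha(x)E_\alpha^2 .
\end{equation}

\begin{lemma}\label{lem:H}
The elements $H(x)$, $x\in\h$, commute.
\end{lemma}
\begin{proof}
Outside type $G_2$ this is part of \cite[Theorem B]{Lu}. See Appendix \ref{app:H} for a uniform proof.
\end{proof}

\subsection{The connection}

We write $J^\iota(dx)$ for the constant one-form on $\h$ given by the linear map $J^\iota|_\h$, and likewise for other linear maps.

\begin{definition}\label{def:conn}
The \emph{trigonometric boundary Casimir connection} is $\nabla=d-A$, where
\begin{equation}\label{eq:A}
A=J^\iota(dx)'+J^\iota(dx)''+\pi h\sum_{\alpha>0}\Big(\cot(\pi\alpha)\big(B_\alpha'^2+B_\alpha''^2\big)+\frac{2B_\alpha'B_\alpha''}{\sin(\pi\alpha)}\Big)d\alpha .
\end{equation}
\end{definition}

The coefficients of $A$ lie in the degree one part of $\YY$. Applying the counit to the second factor gives \eqref{eq:one}. By \eqref{eq:H}, formula \eqref{eq:A} remains true after the simultaneous substitutions
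\begin{equation}\label{eq:subst}
J^\iota\rightsquigarrow H,\qquad \cot\rightsquigarrow\cot-\ii .
\end{equation}
After these substitutions, the summand indexed by $\alpha$ tends to $0$ as $\Imag\alpha\to-\infty$.

\begin{lemma}\label{lem:wall}
Near a point that lies only on the wall of $a=\alpha+k$, we have $A=-hd_\alpha n_a^2\,\frac{da}a+A^{\rm reg}$ with $A^{\rm reg}$ holomorphic. The pullback of $A^{\rm reg}$ to the wall commutes with $n_a$.
\end{lemma}
\begin{proof}
The residues of $\pi\cot(\pi\alpha)$ and $\pi/\sin(\pi\alpha)$ are $1$ and $(-1)^k$, which gives the first claim.

On the wall we have $d\alpha=0$, and $J^\iota(y)$ commutes with $n_\alpha$ when $\alpha(y)=0$. The summand of \eqref{eq:A} indexed by a root $\beta$ is unchanged under $\beta\mapsto-\beta$. It is therefore enough to consider the sum over one $\alpha$-string $\{\beta+j\alpha\}$ in $\Phi\setminus\{\pm\alpha\}$. On the wall this sum is $\pi h\,d\beta$ times
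\[
\cot(\pi\beta)\sum_j\big(B'^2_{\beta+j\alpha}+B''^2_{\beta+j\alpha}\big)+\frac2{\sin(\pi\beta)}\sum_j(-1)^{jk}B'_{\beta+j\alpha}B''_{\beta+j\alpha}.
\]
The vectors $B_{\beta+j\alpha}$ are orthogonal and have equal norms. The skew operator $\ad n_\alpha$ preserves their span and changes $j$ by $\pm1$. Hence $\sum_jB_{\beta+j\alpha}\ot B_{\beta+j\alpha}$ is invariant under $n_\alpha'+n_\alpha''$, and $\sum_j(-1)^jB_{\beta+j\alpha}\ot B_{\beta+j\alpha}$ is invariant under $n_\alpha'-n_\alpha''$. The first fact also shows that $n_\alpha$ commutes with $\sum_jB^2_{\beta+j\alpha}$.
\end{proof}

Let $\tilde s_a=\exp(-\frac{\pi\ii}2n_a)$ and $\tilde s_i=\tilde s_{a_i}$. Since $\ad n_a$ is locally finite, $\Ad\tilde s_a$ is an automorphism of $\YY$.

\begin{theorem}\label{thm:flat}
The connection $\nabla$ is flat, and $\Ad\tilde s_a(s_a^*A)=A$ for every affine root $a$.
\end{theorem}
\begin{proof}
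Clearly $dA=0$. By Lemma \ref{lem:wall}, $A\wedge A$ has no pole along any wall. Its coefficients are rational functions of $e^{\pi\ii\alpha_1},\dots,e^{\pi\ii\alpha_\ell}$, so they are Laurent polynomials. They are bounded at infinity on every line $x+\ii\R y$ with $y$ real and regular, so they are constant. Now let $\Imag\alpha\to-\infty$ for all $\alpha>0$. Then $A\to H(dx)'+H(dx)''$, and Lemma \ref{lem:H} gives $A\wedge A=0$.

The element $\exp(-\frac{\pi\ii}2n_\alpha)$ is the standard lift of $s_\alpha$ \cite[Proposition 3.5]{BK}. It sends $B_\beta$ to $\epsilon B_{s_\alpha\beta}$ for some sign $\epsilon$, and its inverse sends $B_\beta$ to $(-1)^{\beta(\alpha^\vee)}\epsilon B_{s_\alpha\beta}$. Both send $J^\iota(x)$ to $J^\iota(s_\alpha x)$ for $x\in\h$. Thus $\Ad\tilde s_a$ sends $B'_\beta B''_\beta$ to $(-1)^{k\beta(\alpha^\vee)}B'_{s_\alpha\beta}B''_{s_\alpha\beta}$. Since $\beta\circ s_a=s_\alpha\beta-k\beta(\alpha^\vee)$, the sine acquires the same sign, and the second claim follows.
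\end{proof}

\subsection{Monodromy}

We consider two kinds of modules. A \emph{numerical} module is finite-dimensional, and $h$ acts on it by a number in $\C\setminus\Q$. A \emph{formal} module is finitely generated over $\C[[h]]$. Differential equations on a formal module are solved modulo each power of $h$.

A $\YY$-module is \emph{integrable} if $n_0,\dots,n_\ell$ are diagonalizable with integer eigenvalues. On such a module the $\tilde s_i$ satisfy the braid relations. Indeed, let $m_{ij}<\infty$ be the order of $s_is_j$. The standard lift of an alternating word of length $m_{ij}-1$ ending in $s_i$ carries $(e_j,f_j)$ to $(e_k,f_k)$, where $k\in\{i,j\}$. So the same word in the $\tilde s$ conjugates $n_j$ to $n_k$, and exponentiating gives the relation.

Let $\Gamma(M)$ be the space of flat $M$-valued sections on $\Al$. For integrable $M$, the \emph{monodromy representation} of the affine braid group on $\Gamma(M)$ is
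\begin{equation}\label{eq:sigma}
(\sigma_if)(x)=\tilde s_i\,f(s_ix).
\end{equation}
Here $f$ is continued from $\Al$ to $s_i\Al$ by passing their common wall on the side $\Imag a_i>0$. This is the affine form of the definition in \cite[\S2.2]{BM}. With $\Ad\tilde s_i$ in place of $\tilde s_i$, formula \eqref{eq:sigma} also defines automorphisms of the algebra of $\widehat\YY$-valued solutions of $dX=[A,X]$ on $\Al$.

\section{$\iota$quantum groups and wall operators}\label{sec:wall}

\subsection{Affine $\iota$quantum groups}

Write $q^x=e^{2\pi\ii hx}$, $q_i=q^{d_i}$ and $[x]_i=(q_i^x-q_i^{-x})/(q_i-q_i^{-1})$. For formal $h$ we have $[x]_i\in x+h\C[x][[h]]$. Let $U$ be the quantum loop algebra, with Chevalley generators $E_i,F_i,K_i^{\pm1}$, $0\le i\le\ell$. With the coproduct of \cite[\S4.1]{BM}, the elements $B_i=F_i+q_i^{-1}E_iK_i^{-1}$ satisfy
\begin{equation}\label{eq:coprod}
\Delta(B_i)=B_i\ot K_i^{-1}+1\ot B_i .
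\end{equation}
Fix $i$, and put $p_0=x-y$ and $p_k=x^2-(q_i^k+q_i^{-k})xy+y^2-[k]_i^2$ for $k>0$. Let $P_r$ be the product of the $p_k$ over $0\le k\le r$ with $k\equiv r\bmod2$. For $k>0$ we have $p_k(x,[m]_i)=(x-[m+k]_i)(x-[m-k]_i)$, so
\begin{equation}\label{eq:factor}
P_r(x,[m]_i)=\prod_{k=0}^r\big(x-[m+r-2k]_i\big).
\end{equation}
Let $x$ and $y$ act by left and right multiplication by $B_i$. The \emph{$\iota$Serre relations} are
\begin{equation}\label{eq:serre}
P_{-a_{ij}}(x,y)\cdot B_j=0\qquad(i\ne j).
\end{equation}
Multiplied out, these are the usual defining relations of the subalgebra of $U$ generated by the $B_i$, see \cite[\S7]{Ko} and \cite[\S3]{BaK}. We let $U^\iota$ be the algebra, over $\C$ or $\C[[h]]$, with generators $B_0,\dots,B_\ell$ and relations \eqref{eq:serre}. At $h=0$ these relations present $\fo$ \cite[\S\S2--3]{St}. Thus $U^\iota/hU^\iota=U(\fo)$, with $B_i\mapsto\ii(f_i-e_i)$. Accordingly we take the classical limit of $U$ to be $E_i\mapsto-\ii e_i$, $F_i\mapsto\ii f_i$.

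\begin{definition}
An element $X$ of an algebra has \emph{width $r$} with respect to an element $N$ if $\prod_{k=0}^r(\ad N-r+2k)\,X=0$.
\end{definition}

\begin{lemma}\label{lem:width}
If $B_i=[N]_i$ and $B_j$ has width $-a_{ij}$ with respect to $N$, then \eqref{eq:serre} holds. The converse is true if $N$ is a diagonalizable matrix with integer eigenvalues and $q$ is not a root of unity.
\end{lemma}
\begin{proof}
If $[N,X]=kX$, then $P_r\cdot X=X\,P_r([N+k]_i,[N]_i)$. Apply \eqref{eq:factor}. For the converse, use that $m\mapsto[m]_i$ is injective on $\Z$.
\end{proof}

\subsection{$\iota$quantum Weyl group}

A $U^\iota$-module is \emph{integrable} if each $B_i$ is diagonalizable with eigenvalues $[m]_i$, $m\in\Z$. The parities of the integers $m$ supply the $\iota$weights of \cite{WZ}. On the $[m]_i$-eigenspace, the generator of the $\iota$quantum Weyl group is
\begin{equation}\label{eq:series}
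\iT_i=\sum_{k\ge0,\ k\equiv m\bmod 2}(-q_i)^{-k/2}B_{i,\overline k}^{(k)} .
\end{equation}
The $\iota$divided power $B^{(k)}_{i,\overline k}$ is a polynomial with leading term $B_i^k/[k]_i!$, and it vanishes at $[m]_i$ when $|m|<k$ and $m\equiv k\bmod 2$. We take $(-q_i)^{1/2}=\ii q_i^{1/2}$. The series is summed in \cite[Proposition 6.2]{BM}:
\begin{equation}\label{eq:iT}
\iT_i=\ii^{-m}q_i^{-m^2/2}\quad\text{on the $[m]_i$-eigenspace of $B_i$.}
\end{equation}

\subsection{Wall operators}

Let $\mathcal R$ be a nonnegatively graded algebra. On a ball centered on a hyperplane $a=0$, let $A=R\,\frac{da}a+A^{\rm reg}$ be a one-form with values in a finite-dimensional subspace of $\mathcal R_1$. Assume that $R$ is constant, $A^{\rm reg}$ is holomorphic and $dA=A\wedge A=0$. Let $n\in\mathcal R_0$ commute with $R$ and with the pullback of $A^{\rm reg}$ to $a=0$.

\begin{lemma}\label{lem:N}
There is a unique holomorphic $\widehat{\mathcal R}$-valued function $N=\sum_kN^{(k)}$ with $dN=[A,N]$ and $N|_{a=0}=n$.
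\end{lemma}
\begin{proof}
We need $N^{(0)}=n$, $dN^{(k+1)}=[A,N^{(k)}]$ and $N^{(k+1)}|_{a=0}=0$. By induction the form $[A,N^{(k)}]$ is holomorphic, and it pulls back to zero on $a=0$. It is closed by flatness. So it has a unique primitive that vanishes on $a=0$.
\end{proof}

We call $N$ the \emph{wall operator}. Its components are iterated integrals along any segment starting on the wall. They therefore depend continuously on $A^{\rm reg}$ and are compatible with graded homomorphisms.

\begin{lemma}\label{lem:spec}
Let $\rho:\mathcal R\to\mathcal E$ be an algebra homomorphism. Suppose that $\rho(n)$ lies in a finite-dimensional subspace $L$ that is stable under commutators with the coefficients of $\rho(A)$. Suppose also that $\ad\rho(R)|_L$ has no positive integer eigenvalue. Then $\sum_k\tau^k\rho(N^{(k)})$ converges for small $\tau$, and it continues holomorphically to the complement of a closed discrete subset of $\C\setminus\{0,1\}$. Its value at $\tau=1$ is the unique holomorphic $L$-valued solution of $dN=[\rho(A),N]$ with boundary value $\rho(n)$.
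\end{lemma}
\begin{proof}
Solve $dN=\tau[\rho(A),N]$ by a power series in $a$, on a family of lines transversal to the wall. The coefficient of $a^k$ is found by inverting $k-\tau\ad\rho(R)$. Whenever these operators are invertible for all $k\ge1$, the Frobenius method gives a unique solution, holomorphic in all parameters. Its Taylor coefficients in $\tau$ obey the recursion of Lemma \ref{lem:N}. The equations in the remaining directions thus hold for small $\tau$, hence for all allowed $\tau$.
\end{proof}

By the same continuation in $\tau$, an identity between wall operators in $\widehat{\mathcal R}$ remains valid after specialization.

Lemma \ref{lem:wall} gives a wall operator $N_a$ of $\nabla$ for each affine root. We continue $N_i:=N_{a_i}$ from the $i$-th face to all of $\Al$. Lemma \ref{lem:spec} applies to $\End(M)$ for every integrable numerical module $M$, since the eigenvalues of $\ad R$ lie in $h\Z$. It also applies to $\End(M/h^kM)$ for every formal module. In both cases $N_i$ acts on $\Gamma(M)$ by pointwise multiplication.

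\begin{proposition}\label{prop:local}
In these cases $N_i$ is conjugate to $n_i$. If $M$ is integrable, then $\sigma_i=\ii^{-N_i}q_i^{-N_i^2/2}$ on $\Gamma(M)$. If $X$ is a $\widehat\YY$-valued solution of $dX=[A,X]$ with $[N_i,X]=kX$, then $\sigma_iX=\ii^{-k}q_i^{-N_i^2/2}Xq_i^{N_i^2/2}$.
\end{proposition}
\begin{proof}
Restrict to a line perpendicular to the $i$-th face, with coordinate $a=a_i$, and let $R=-hd_in_i^2$. There is a unique fundamental solution $G(a)a^R$ with $G$ holomorphic and $G(0)=1$. Uniqueness gives $N_i=Gn_iG^{-1}$ and $\Ad\tilde s_i(G(-a))=G(a)$. Hence $\sigma_i$ sends $G(a)a^Rv$ to $G(a)a^R\tilde s_ie^{\pi\ii R}v$, and $\tilde s_ie^{\pi\ii R}=\ii^{-n_i}q_i^{-n_i^2/2}$. The adjoint case is the same.
\end{proof}

\section{The rational connection in rank two}\label{sec:ranktwo}

In this section $\g$ is semisimple of rank two, and the invariant form may be rescaled by a positive number. The connection \eqref{eq:rat} is flat \cite[Theorem 8.7]{BK}, and $n_i=n_{\alpha_i}$ commutes with $\sum_{\alpha>0}B_\alpha^2$. So there are wall operators $N_1,N_2$ on the dominant chamber, with values in $U(\fk)[[h]]$.

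\begin{proposition}\label{prop:ranktwo}
For $\{i,j\}=\{1,2\}$, the element $[N_j]_j$ has width $-a_{ij}$ with respect to $N_i$.
\end{proposition}

We need one computation for $\fsl_2$. Let $V$ be a unitary irreducible $\fsl_2$-module with an orthonormal weight basis, and write $n=n_\alpha$. Let $\eta\in\ii\R\setminus\{0\}$ and $q=e^{2\pi\ii\eta}$. Call an operator on $V$ \emph{standard} if a diagonal matrix conjugates it to the matrix of $F+q^{-1}EK^{-1}$ on the $q$-deformation of $V$. Equivalently, it is tridiagonal with zero diagonal, and the products of its symmetric entries take certain nonzero values. This is a closed condition.

\begin{lemma}\label{lem:rankone}
Suppose that $\dim V\le3$. For $m\in\Z$, let $\nu_m(s)$ be the holomorphic solution of
\[
\frac{d\nu}{ds}=\Big[-\frac{\eta(m+n)^2}s-\frac\ii2\alpha^\vee,\ \nu\Big],\qquad\nu(0)=m+n .
\]
There are standard operators $X(s)$, independent of $m$, such that $[\nu_m(s)]_q=[m]_q\,q^{-\alpha^\vee}+X(s)+o(1)$ as $s\to+\infty$.
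\end{lemma}
\begin{proof}
See Appendix \ref{app:rankone}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ranktwo}]
In type $A_1\times A_1$ the $N_i=n_i$ are constant and commute. In types $A_2$, $B_2$, $G_2$, let $V$ be a fundamental module of dimension $3$, $4$, $7$ respectively, and let $\cV$ be its $q$-deformation. The weights of $V$ have multiplicity one and form a chain whose steps are simple roots. All $\alpha_i$-strings have at most three elements.

Give $V$ an inner product with $x_\alpha^*=x_{-\alpha}$, and take $h\in\ii\R\setminus\{0\}$. All connections below are then unitary on the real chamber. Write $N_i^M$ for the wall operators on $M=V^{\ot p}$. We show by induction on $p$ that the pair $([N_1^M]_1,[N_2^M]_2)$ is conjugate to the pair $(B_1,B_2)$ on $\cV^{\ot p}$. Both pairs vanish for $p=0$.

\emph{Step 1: adding an irregular term.} On $M\ot V$ put
\[
L=h\sum_{\alpha>0}\frac{d\alpha}\alpha\Delta(B_\alpha^2),\qquad\widetilde A=L-\ii\,(1\ot dx).
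\]
The commutator $[1\ot dx,\Delta(B_\alpha)]$ is a multiple of $d\alpha$. So $d-\widetilde A$ is flat, and it has wall operators $\widetilde N_i$ with boundary values $\Delta(n_i)$. The pullback of $\widetilde A$ under $x\mapsto\epsilon x$ tends to $L$ as $\epsilon\to0$, so $\widetilde N_i(\epsilon x)\to N_i^{M\ot V}(x)$. The pairs $(\widetilde N_1,\widetilde N_2)(\epsilon x)$ lie in one orbit of the unitary group, and this orbit is closed. Hence $(\widetilde N_1,\widetilde N_2)$ is conjugate to $(N_1^{M\ot V},N_2^{M\ot V})$.

\emph{Step 2: behavior at infinity.} Write
\[
L=L^0+\sum_{\alpha>0}\ \sum_{k=\pm1,\pm2}\frac{d\alpha}\alpha P_{\alpha,k},\qquad L^0=h\sum_{\alpha>0}\frac{d\alpha}\alpha\big(B_\alpha^2\ot1-1\ot\kappa_\alpha\big),
\]
where $P_{\alpha,k}$ has weight $k\alpha$ in the factor $V$. Let $\cF$ and $\cF^M$ be unitary fundamental solutions of $d-\widetilde A$ and of \eqref{eq:rat} on $M$. The matrix $D=e^{-\ii x}\prod_{\alpha>0}\alpha(x)^{-h\kappa_\alpha}$ on $V$ is diagonal and unitary, and $\cF^0=\cF^M\ot D$ solves $d\cF^0=(L^0-\ii(1\ot dx))\cF^0$. Set $Q=\sum_{\alpha,k}\ii P_{\alpha,k}/(k\alpha)$. Then $[\ii(1\ot dx),Q]=L^0-L$, and so
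\[
d\big((\cF^0)^{-1}(1+Q)\cF\big)=(\cF^0)^{-1}\big(dQ+QL-L^0Q\big)\cF .
\]
The norm of the right side is at most a constant times
\[
\frac{|d\log\alpha_1|+|d\log\alpha_2|}{\min(\alpha_1,\alpha_2)} .
\]
Let $c_i(s)$ be the point with $\alpha_i=s$ and $\alpha_j=s^2$. The bound is integrable along each curve $c_i$ at infinity. Its integral over the broken line from $c_1(s)$ through $\alpha_1=\alpha_2=s$ to $c_2(s)$ is $O(s^{-1}\log s)$. Therefore $(\cF^0)^{-1}\cF$ has the same unitary limit $\Theta$ along $c_1$ and $c_2$.

\emph{Step 3: reduction to rank one.} Consider the segment $\alpha_j=s^2$, $0<\alpha_i\le s$. The roots $\alpha\ne\alpha_i$ contribute $O(s^{-2})\,d\alpha_i$ to $\widetilde A$. The direction of the segment differs from $\frac12\alpha_i^\vee$ by an element of $\ker\alpha_i$, which commutes with the $\fsl_2$ of $\alpha_i$. Decompose $M$ into eigenspaces of $n_i$ and $V$ into $\alpha_i$-strings. By unitarity, $\widetilde N_i(c_i(s))$ differs by $O(s^{-1})$ from the corresponding direct sum of the operators $\nu_m(s)$, with $\eta=hd_i$. In the same way $N_i^M(c_i(s))=n_i+O(s^{-1})$. Lemma \ref{lem:rankone} now gives
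\[
[\widetilde N_i]_i=[N_i^M]_i\ot K_i^{-1}+1\ot X_i(s)+o(1)\quad\text{at }c_i(s),
\]
where $X_i(s)$ is a direct sum of standard operators on the $\alpha_i$-strings. Conjugate by $\cF^0$ and let $s\to\infty$. The matrices $\cF^{-1}\widetilde N_i\cF$ and $(\cF^M)^{-1}N_i^M\cF^M$ are constant. Hence $D^{-1}X_i(s)D$ has a limit $X_i$, again standard on each string, and
\[
\Theta\,\cF^{-1}[\widetilde N_i]_i\cF\,\Theta^{-1}=(\cF^M)^{-1}[N_i^M]_i\cF^M\ot K_i^{-1}+1\ot X_i .
\]
The operators $X_1$ and $X_2$ occupy different steps of the chain of weights. So one diagonal matrix conjugates $(X_1,X_2)$ to $(B_1,B_2)|_\cV$. By \eqref{eq:coprod}, this completes the induction.

By Lemma \ref{lem:width}, the required identity holds on $V^{\ot p}$ for all $h\in\ii\R\setminus\{0\}$. It is holomorphic at $h=0$, so it holds in $\End(V^{\ot p})[[h]]$. The modules $V^{\ot p}$ separate the elements of $U(\g)$, which finishes the proof.
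\end{proof}

\section{Monodromic realization of affine $\iota$quantum Weyl groups}\label{sec:monodromy}

We return to an arbitrary simple $\g$ and to the wall operators of $\nabla$.

\begin{proposition}\label{prop:serre}
For $i\ne j$ in $\{0,\dots,\ell\}$, the $\widehat\YY$-valued function $[N_j]_j$ has width $-a_{ij}$ with respect to $N_i$.
\end{proposition}
\begin{proof}
\emph{The case $\g\ne\fsl_2$.} Let $S=\prod_{k=0}^{-a_{ij}}(\ad N_i+a_{ij}+2k)[N_j]_j$. It satisfies $dS=[A,S]$, so its lowest nonzero homogeneous component, if there is one, is constant. It is thus enough to show that each component of $S$ tends to $0$ along some path in $\Al$.

Choose $x_*$ in the relative interior of the face $a_i=a_j=0$ of the alcove. The affine roots vanishing at $x_*$ form a finite root system with base $\{a_i,a_j\}$. The corresponding $x_a$ generate a rank two subalgebra of $\g[t^{\pm1}]$. Its Chevalley fixed subalgebra lies in $\fo$, and so maps to $\fk\oplus\fk$. Pull $A$ back by $y\mapsto x_*+\epsilon y$, for $y$ in the span of $\alpha_i^\vee$ and $\alpha_j^\vee$. The result is the image of the rank two form in \eqref{eq:rat}, plus a holomorphic form of size $O(\epsilon)$. For $y$ in the dominant chamber, $N_i(x_*+\epsilon y)$ and $N_j(x_*+\epsilon y)$ therefore converge in each degree to the images of the rational wall operators. Proposition \ref{prop:ranktwo} gives $S(x_*+\epsilon y)\to0$.

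\emph{The case $\g=\fsl_2$.} Here the two walls do not meet. We obtain them as a limit of two parallel walls for $\fsl_3$, where the proposition is already proved.

So let $\g=\fsl_3$ and $a=1-\alpha_1=s_0(a_2)$. The convex set
\[
\mathcal D=\{x\in\h\mid \alpha_1(x)\in(0,1),\ \Imag\alpha_2(x)<0\}
\]
meets no wall. Its closure contains $\Al$ and $s_0\Al$, and $\Imag a_0>0$ on it. Continue $N_1$ and $N_a$ from the two sides of $\mathcal D$ through $\mathcal D$ to $\Al$. By equivariance, $\sigma_0N_a=\pm N_2$.

Let $X$ be a solution of $dX=[A,X]$ of width $1$ with respect to $N_0$. Proposition \ref{prop:local} and the identities $[x]-q[x\mp1]=\pm q^{1\mp x}$, together with their versions for $q^{-1}$, give
\[
\sigma_0^{\pm1}X=\mp\ii\big(q^{\mp1/2}[N_0]X-q^{\pm1/2}X[N_0]\big).
\]
Thus $[N_a]=\pm\sigma_0^{-1}[N_2]$ is a linear combination of $[N_0][N_2]$ and $[N_2][N_0]$. Both factors have width $1$ with respect to $N_1$, so $[N_a]$ has width $2$ with respect to $N_1$. Likewise $\sigma_0[N_1]$ has width $2$ with respect to $N_2$. Applying $\sigma_0^{-1}$, we see that $[N_1]$ has width $2$ with respect to $N_a$.

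Restrict to the segment $\frac s2\alpha_1^\vee+\zeta\varpi_2^\vee$, $0\le s\le1$, and let $\Imag\zeta\to-\infty$. Write $A$ as in \eqref{eq:subst}. The summands of $\alpha_2$ and $\alpha_1+\alpha_2$ disappear, and both width identities pass to the wall operators of the limiting form. By \eqref{eq:H}, the coefficients of this form lie in the subalgebra of $Y\ot Y$ spanned by the elements of nonnegative $\ad\varpi_2^\vee$-weight. Taking the component of weight zero is a homomorphism on this subalgebra, and it sends $H(\alpha_1^\vee)$ to $T(\alpha_1^\vee)+\hbar E_{\alpha_1}^2$. It therefore sends the limiting form to the form \eqref{eq:A} of $\fsl_2$, under the embedding $Y(\fsl_2)\subset Y(\fsl_3)$. This proves both identities for $\fsl_2$.
\end{proof}

Fix $x_0\in\Al$, and identify $\Gamma(M)$ with $M$ by evaluation at $x_0$.

\begin{theorem}\label{thm:monodromy}
The assignment $B_i\mapsto[N_i(x_0)]_i$ defines a homomorphism $\Psi:U^\iota\to\widehat\YY$. If $M$ is a formal module or an integrable numerical module, then $B_i\mapsto[N_i]_i$ makes $\Gamma(M)$ a $U^\iota$-module, functorially in $M$. If $M$ is integrable, then so is $\Gamma(M)$, and
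\[
\sigma_i=\iT_i\quad\text{on }\Gamma(M),\qquad0\le i\le\ell .
\]
\end{theorem}
\begin{proof}
The relations \eqref{eq:serre} follow from Proposition \ref{prop:serre} and Lemma \ref{lem:width}. They specialize by Lemma \ref{lem:spec}. The last assertion follows from Proposition \ref{prop:local} and \eqref{eq:iT}.
\end{proof}

\section{The converse over formal power series}\label{sec:converse}

In this section $h$ is formal. The set
\[
\Pi=\{\xi\in\C\mid|\Imag\xi|<\pi\}\cup\pm(\pi\ii+\R_{>0})
\]
is stable under negation, and $\exp$ maps it bijectively onto $\C^\times\setminus\{-1\}$.

\subsection{Classical limits}

Call $\bxi=(\xi_1,\dots,\xi_r)$ \emph{admissible} if the $2r+2$ numbers $\pm1,e^{\pm\xi_j}$ are distinct. Let $\fd=\fc\oplus\fc\oplus\g[u]^{\oplus r}$, graded by the degree in $u$. We define two \emph{expansion maps} to $\widehat\fd$:
\begin{align*}
\fo\ni f&\longmapsto\big(f(e^u),\,f(-e^u),\,f(e^{\xi_1+u}),\dots,f(e^{\xi_r+u})\big),\\
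\fc\oplus\fc\ni(f,g)&\longmapsto\big(f(u),\,g(u),\,f(\xi_1+u),\dots,f(\xi_r+u)\big).
\end{align*}
Let $\fl$ be $\fo$ or $\fc\oplus\fc$, and let $\fl^{(k)}$ be the preimage of $\widehat\fd_{\ge k}$. By the Chinese remainder theorem, $\fl/\fl^{(k)}\cong\fd/\fd_{\ge k}$. Let $\mathcal K\subset U(\fl)$ be the ideal generated by $\fl^{(1)}$.

\begin{lemma}\label{lem:classical}
\begin{enumerate}
\item Every ideal of finite codimension in $\fo$ contains some $\fo^{(k)}$, for some admissible $\bxi$ with entries in $\Pi$.
\item Expansion induces isomorphisms $U(\fl)/\mathcal K^k\cong U(\fd)/U(\fd)_{\ge k}$.
\item A finite-dimensional $\fl$-module is killed by a power of $\mathcal K$ if and only if it is killed by some $\fl^{(k)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\fo=Z\fk\oplus Zw\fp$, where $Z=\C[t+t^{-1}]$ and $w=t-t^{-1}$. The same holds for $\fc$, with $Z=\C[u^2]$ and $w=u$.

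(1) If $I$ has finite codimension, then $ZI\supset P\fo$ for some nonzero $P\in Z$. Hence $I\supset[\fo,I]=[\fo,ZI]\supset P[\fo,\fo]\supset Pw^2\fo$.

(2) Let $Q=\prod_j(t+t^{-1}-e^{\xi_j}-e^{-\xi_j})$. Then $\fo^{(k)}$ is $(Qw)^kZ(\fk\oplus w\fp)$ for even $k$ and $(Qw)^kZ(\fp\oplus w\fk)$ for odd $k$. So $\fo^{(k+1)}=[Qw\fp,\fo^{(k)}]$, and $\fo^{(k)}\subset\mathcal K^k$. The case of $\fc\oplus\fc$ is identical. Finally, $U(\fd)$ is generated in degrees $0$ and $1$, so $U(\fd)_{\ge k}=(U(\fd)_{\ge1})^k$.

(3) One direction follows from $\fl^{(k)}\subset\mathcal K^k$. For the other, $\fd_{\ge1}/\fd_{\ge k}$ is a nilpotent ideal contained in the derived algebra of $\fd/\fd_{\ge k}$. It therefore kills every finite-dimensional simple module.
\end{proof}

\begin{lemma}\label{lem:PBW}
The inclusion $Y^\iota\subset Y$ identifies $Y^\iota/hY^\iota$ with $U(\fc)$.
\end{lemma}
\begin{proof}
This is the PBW theorem for $Y^\iota$, compare \cite{BR,Lu}. Appendix \ref{app:PBW} derives it in all types from Theorem \ref{thm:monodromy}.
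\end{proof}

\subsection{Completions}

Let $\DD=\YY\ot Y^{\ot r}$, with tensor products over $\C[h]$. This algebra is graded and torsion free, and $\DD/h\DD=U(\fd)$. The iterated coproduct of the first factor of $\YY$, followed by the shifts $\mathrm{sh}_{\xi_j}$, gives a homomorphism $\delta_\bxi:\YY\to\DD$. Modulo $h$ it is the expansion map.

The coefficients of $\delta_\bxi(A)$ lie in $\h^{\oplus r}+C$, for some finite-dimensional $\ad\h^{\oplus r}$-stable subspace $C\subset\DD_1$. So Lemma \ref{lem:spec} applies to $\DD/\DD_{\ge k}$, with $L=\sum_{p<k}(\ad C)^p\fd_0$. The specialized wall operators define a homomorphism
\[
\Psi_\bxi:U^\iota\to\widehat\DD,\qquad B_i\mapsto[N_i(x_0)]_i .
\]
Modulo $h$, the form $\delta_\bxi(A)$ is $(u+\xi)\,dx$ on each summand of $\fd$, where $\xi$ is $0$ or $\xi_j$. Hence $\Psi_\bxi$ reduces to the expansion map of $\fo$, followed by the automorphisms $\exp\ad((u+\xi)x_0)$ of the summands.

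\begin{lemma}\label{lem:completion}
Let $\varphi:\mathcal B\to\widehat\DD$ be $\delta_\bxi$, or any $\C[[h]]$-algebra homomorphism $U^\iota\to\widehat\DD$ congruent to $\Psi_\bxi$ modulo $h$. Put $\mathcal I=\varphi^{-1}(\widehat\DD_{\ge1})$. Then $\varphi$ induces isomorphisms $\mathcal B/\mathcal I^k\cong\DD/\DD_{\ge k}$.
\end{lemma}
\begin{proof}
The ideal $\mathcal I$ is the preimage of $\mathcal K$, so modulo $h$ the claim is Lemma \ref{lem:classical}(2). Since $h$ is nilpotent in the target, the map is onto. Suppose that $\varphi(b)\in\widehat\DD_{\ge k}$. Then $b=b_1+hb_2$ with $b_1\in\mathcal I^k$. Since $\DD$ is graded and torsion free, $\varphi(b_2)\in\widehat\DD_{\ge k-1}$. By induction $b_2\in\mathcal I^{k-1}$, so $b\in\mathcal I^k$.
\end{proof}

Let $\mathcal C_\Pi$ be the category of formal $\YY$-modules $M$ such that $M/hM$ is killed by $P\fc\oplus u^{2k}\fc$, for some $k$ and some nonzero even polynomial $P$ with roots in $\Pi$.

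\begin{theorem}\label{thm:converse}
The functor $\Gamma$ is an equivalence from $\mathcal C_\Pi$ to the category of all formal $U^\iota$-modules. A module $M$ is integrable if and only if $\Gamma(M)$ is. Consequently, the $\iota$quantum Weyl group action on every integrable formal $U^\iota$-module is the monodromy of $\nabla$ on a module in $\mathcal C_\Pi$.
\end{theorem}
\begin{proof}
Fix an admissible $\bxi$ with entries in $\Pi$, and let $\mathcal B$ be $\YY$ or $U^\iota$. By Lemma \ref{lem:completion}, a formal $\mathcal B$-module whose reduction is killed by a power of $\mathcal K$ is the same as a continuous $\widehat\DD$-module that is finitely generated over $\C[[h]]$. For such a module $X$, uniqueness of wall operators gives $\Gamma(\delta_\bxi^*X)=\Psi_\bxi^*X$. So $\Gamma$ is an equivalence between these two subcategories. By Lemma \ref{lem:classical}, any two objects on either side lie in one such subcategory. This proves the first claim.

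The second claim holds because $N_i$ is conjugate to $n_i$, and $[N_i]_i-[m]_i$ is $N_i-m$ times a unit of $\C[N_i][[h]]$. The last claim is then Theorem \ref{thm:monodromy}.
\end{proof}

\section{Tensor products of Yangian modules}\label{sec:tensor}

\subsection{Compatibility with the coproduct}

Let $\mathrm{rot}_z$ be the automorphism of $U$ that multiplies $E_0$ by $z$ and $F_0$ by $z^{-1}$, and write $\cV(z)=\mathrm{rot}_z^*\cV$. For formal $h$, we let $U$ denote the $\C[[h]]$-algebra generated by the Chevalley generators. Gautam and Toledano Laredo constructed a homomorphism $\mathsf G:U\to\widehat Y$ whose classical limit is $t\mapsto e^u$ \cite[Theorem 1.4]{GTL1}. Here we pass to Chevalley generators by \cite{Be} and rescale them to fit our classical limit.

\begin{proposition}\label{prop:tensor}
For each $\xi\in\C\setminus\pi\ii\Z$ there is a homomorphism $\mathsf G_\xi:U\to\widehat Y$ with classical limit $f\mapsto\exp\ad((u+\xi)x_0)\,f(e^{\xi+u})$, such that the following holds. For every admissible $\bxi$, the homomorphism $\Psi_\bxi$ is conjugate by an element of $1+h\widehat\DD$ to
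\[
(\Psi\ot\mathsf G_{\xi_1}\ot\dots\ot\mathsf G_{\xi_r})\circ\Delta^{(r)} .
\]
\end{proposition}

For the proof, number the tensor factors $\YY,Y,\dots,Y$ of $\DD$ by $0,\dots,r$. Let $\mathrm{in}_j$ be the inclusion of the $j$-th factor, and let $\pi_j$ apply the counit to all other factors.

\begin{lemma}\label{lem:split}
Let $\gamma$ be a filtered $\C[[h]]$-algebra automorphism of $\widehat\DD$ with $\gamma\equiv1\bmod h$, and put $\gamma_j=\pi_j\gamma\,\mathrm{in}_j$. Then $\gamma=\Ad(F)\circ(\gamma_0\ot\dots\ot\gamma_r)$ for some $F\in1+h\widehat\DD$.
\end{lemma}
\begin{proof}
First, $U(\fc)$ and $U(\g[u])$ have center $\C$. Indeed, suppose that $f$ is a nonconstant invariant in the symmetric algebra, and let $y_bu^p$ be the variables of the highest degree that occurs in $f$. Apply $\ad(xu^k)$ with $k\in\{1,2\}$ and collect the variables of degree $p+k$. This gives $\sum_b[x,y_b]\ot\partial f/\partial(y_bu^p)=0$ for all $x\in\g$, a contradiction.

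The summands of $\fd$ are finitely generated Lie algebras, so the K\"unneth formula applies to $H^1(\fd,U(\fd))$. Since the centers are trivial, it says that every derivation of $U(\fd)$ has the form $\ad y+\sum_j\partial_j$, where $\partial_j$ is a derivation of the $j$-th factor. Taking homogeneous components extends this to continuous derivations of the completion.

Each $\gamma_j$ is a filtered automorphism, by the argument of Lemma \ref{lem:completion}. So we may assume that all $\gamma_j$ are the identity. Suppose that $\gamma\equiv1+h^k\partial\bmod h^{k+1}$. Then $\partial$ is a continuous derivation with $\pi_j\partial\,\mathrm{in}_j=0$. Writing $\partial=\ad y+\sum\partial_j$, we get $\partial_j=-\ad\pi_j(y)$. Lift $y$ to $\widehat\DD$ and put $\tilde y=y-\sum_j\mathrm{in}_j\pi_j(y)$. Then $\Ad(1+h^k\tilde y)^{-1}\circ\gamma\equiv1\bmod h^{k+1}$. Each $\pi_j(\tilde y)$ is a scalar, so the $\gamma_j$ do not change. Iterating gives $F$.
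\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tensor}]
Put $\mathsf G^0_\xi=\exp\ad(T(x_0)+\xi x_0)\circ\mathsf G\circ\mathrm{rot}_{e^\xi}$ and
\[
\Psi^0_\bxi=(\Psi\ot\mathsf G^0_{\xi_1}\ot\dots\ot\mathsf G^0_{\xi_r})\circ\Delta^{(r)} .
\]
This agrees with $\Psi_\bxi$ modulo $h$. By Lemma \ref{lem:completion}, there is a unique filtered automorphism $\gamma$ with $\Psi_\bxi=\gamma\Psi_\bxi^0$, and $\gamma\equiv1\bmod h$.

The map $\mathsf G^0_\xi$ respects counits, because the counit is the only character of $U$ with all $K_i\equiv1\bmod h$. So for both $\Psi_\bxi$ and $\Psi^0_\bxi$, applying the counit to the $j$-th copy of $Y$ amounts to deleting $\xi_j$. It follows that $\gamma_0$ is the identity and that $\gamma_j$ depends only on $\xi_j$. Set $\mathsf G_{\xi_j}=\gamma_j\mathsf G^0_{\xi_j}$ and apply Lemma \ref{lem:split}.
\end{proof}

\subsection{Fundamental modules}

The finite-dimensional simple modules of highest weight $\varpi_i$ form one orbit under shifts for $Y$, and one orbit under rotations for $U$ \cite[Chapter 12]{CP}. We choose base points in these orbits.

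Let $V_i$ be the fundamental $Y$-module whose highest weight vector is killed by $J(\h)$. We use the graded $\C[h]$-form generated by this vector.

Let $\cV_i$ be Kashiwara's module $W(\varpi_i)$ \cite[\S5]{Ka}, rotated by the constant for which the top composition factor of its classical limit is an evaluation module at $t=1$. The module $W(\varpi_i)$ is defined over $\C[q^{\pm1}]$ by its global basis. Its extremal weight spaces are one-dimensional, and the divided powers $E_j^{(p)}$ or $F_j^{(p)}$ that realize simple reflections permute their global basis vectors.

\begin{lemma}\label{lem:fund}
If $\operatorname{Re}\xi\ne0$, then $\mathsf G_\xi^*V_i\cong\cV_i(e^\xi)$ over $\C((h))$.
\end{lemma}
\begin{proof}
The image of $\mathsf G_\xi$ is dense, so $\mathsf G_\xi^*V_i$ is absolutely simple over $\C((h))$. Reduction modulo $h$ shows that it is of type I, with the same weights as $V_i$. So over the algebraic closure it is $\cV_i(z)$ for some $z$. By Proposition \ref{prop:tensor}, its restriction to $U^\iota$ is $\Gamma(V_i(\xi))$. We determine $z$ by computing one eigenvalue in two ways.

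Let $\lambda$ be the sum of the positive coroots, and let $s_{j_1}\cdots s_{j_l}$ be a reduced word for the translation by $\lambda$. The corresponding gallery crosses the walls of the affine roots $k-\alpha$, with $\alpha>0$ and $1\le k\le\alpha(\lambda)$. Put
\[
\sigma=\sigma_{j_l}\cdots\sigma_{j_1}=\iT_{j_l}\cdots\iT_{j_1},\qquad p=\varpi_i(\lambda)>0,\qquad\varrho=\sum_{\alpha>0}\alpha(\lambda)(\varpi_i,\alpha).
\]

\emph{The monodromy.} By \eqref{eq:sigma}, $(\sigma f)(x)=\varepsilon f(x+\lambda)$, where $\varepsilon=\tilde s_{j_l}\cdots\tilde s_{j_1}$ acts on each weight space by a root of unity. The continuation takes place in the tube where $\Imag\alpha<0$ for all $\alpha>0$. Moving to infinity in the tube, we see that $\sigma$ has the same characteristic polynomial as $\varepsilon e^{H(\lambda)}$. By \eqref{eq:H}, this operator is triangular with respect to weights. On the highest weight vector, $T(\lambda)$ acts by $\xi p-\hbar\varrho/4$. So the top eigenvalue is $q^{-\varrho/2}e^{\xi p}$ times a root of unity. It is the only eigenvalue whose reduction modulo $h$ has absolute value $|e^{\xi p}|$.

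\emph{The $\iota$quantum Weyl group.} On a $U_{q_j}(\fsl_2)$-module, $\iT_j$ is a rescaled Lusztig symmetry followed by a quasi $K$-matrix, which is a series in $E_j$ \cite[Theorem B]{WZ}. So it sends a vector of weight $\mu$ to a sum of vectors of weights $s_j\mu+k\alpha_j$, $k\ge0$. The roots $s_{j_l}\cdots s_{j_{k+1}}(\alpha_{j_k})$ are the positive roots $\alpha$ above. Hence the highest weight vector of $\cV_i(z)$ is an eigenvector of $\sigma$, and only the components of weight $s_j\mu$ contribute to its eigenvalue.

Let $v$ be an extremal vector of weight $\mu$, and let $m=|\mu(\alpha_j^\vee)|$. By \eqref{eq:series}, the component of $\iT_jv$ of weight $s_j\mu$ is $(-q_j)^{-m/2}F_j^{(m)}v$ or $(-q_j)^{-m/2}E_j^{(m)}v$. Along our word the numbers $d_jm$ add up to $\varrho$. The number of factors $E_0$ minus the number of factors $F_0$ is $p$. So the eigenvalue is $q^{-\varrho/2}z^p$ times a nonzero constant.

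Modulo $h$ we have $\sigma=\varepsilon e^{(u+\xi)\lambda}$, so this eigenvalue is the top one found above. Thus $z^p$ is a complex number, and so is $z$. Comparing classical limits gives $z=e^\xi$.
\end{proof}

\begin{theorem}\label{thm:explicit}
Let $h\in\C\setminus\Q$ and $\bxi\in\C^r$, and put
\[
V=V_{i_1}(\xi_1)\ot\dots\ot V_{i_r}(\xi_r),\qquad\cV=\cV_{i_1}(e^{\xi_1})\ot\dots\ot\cV_{i_r}(e^{\xi_r}).
\]
The $U^\iota$-modules $\Gamma(V)$ and $\cV$ have the same composition factors. For $(h,\bxi)$ outside a proper analytic subset they are simple and isomorphic. The monodromy of \eqref{eq:one} on $V$ is then isomorphic to the $\iota$quantum Weyl group representation on $\cV$.
\end{theorem}
\begin{proof}
Consider the trace of a word in the $B_i$ on either module. It is holomorphic in $(h,\bxi)\in(\C\setminus\Sigma)\times\C^r$, where $\Sigma\subset\Q\setminus\{0\}$ is the closed discrete set of resonant values of $h$. Suppose that $\bxi$ is admissible and all $\operatorname{Re}\xi_j\ne0$. By Proposition \ref{prop:tensor} and Lemma \ref{lem:fund}, the two modules are isomorphic over $\C((h))$. So the two traces have the same Taylor series at $h=0$. Such $\bxi$ are dense, so the traces agree everywhere. This proves the first claim.

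For such $\bxi$, the module $\Gamma(V)$ over $\C((h))$ is the pullback under $\Psi_\bxi$ of an outer tensor product of absolutely simple modules. It is absolutely simple by Lemma \ref{lem:completion}. Hence some family of words in the $B_i$ is a basis of $\End(\cV)$ over $\C((h))$. The determinant of this family is a nonzero holomorphic function of $(h,\bxi)$, and $\cV$ is simple away from its zeros. The last claim follows from Theorem \ref{thm:monodromy}.
\end{proof}

\appendix
\section{Technical proofs}\label{app}

\subsection{Proof of Lemma \ref{lem:H}}\label{app:H}

The commutator $[J(dx),E_\beta]$ is a multiple of $d\beta$, and the $T(x)$ commute. So \eqref{eq:H} gives
\[
H(dx)\wedge H(dx)=\frac{\hbar^2}8\sum_{\alpha,\beta>0}d\alpha\wedge d\beta\,[E_\alpha^2-\kappa_\alpha,E_\beta^2].
\]
Every nonzero term has weight $2\gamma$ for some $\gamma\in\Phi_+$. Set $E_\beta=0$ if $\beta$ is not a root. For a positive root $\alpha\ne\gamma$, the component of weight $2\gamma$ in $[B_\alpha^2,C_\fk]=0$ reads
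\[
[\kappa_\alpha,E_\gamma^2]=[E_\alpha^2,E_{\gamma-\alpha}^2]+[E_{-\alpha}^2,E_{\gamma+\alpha}^2].
\]
Therefore
\[
\sum_{\alpha>0}d\alpha\wedge d\gamma\,[\kappa_\alpha,E_\gamma^2]=\sum_{\alpha,\beta\in\Phi,\ \alpha+\beta=\gamma}\operatorname{sgn}(\alpha)\,d\alpha\wedge d\beta\,[E_\alpha^2,E_\beta^2].
\]
The expression $d\alpha\wedge d\beta\,[E_\alpha^2,E_\beta^2]$ is symmetric in $\alpha$ and $\beta$, so the pairs of opposite signs cancel. What remains is the sum over positive pairs. Thus the component of weight $2\gamma$ in $H(dx)\wedge H(dx)$ is zero. \qed

\subsection{Proof of Lemma \ref{lem:rankone}}\label{app:rankone}

The case $\dim V=1$ is trivial. Let $\Lambda=-\alpha^\vee/2$ and $R=-\eta(2mn+n^2)$, and consider
\begin{equation}\label{eq:ode}
g'=(R/s+\ii\Lambda)g .
\end{equation}
For each eigenvalue $k$ of $n$ there is a Frobenius solution at $s=0$ whose leading coefficient is a $k$-eigenvector. The operator $\nu_m(s)$ multiplies this solution by $m+k$.

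At infinity there is one formal solution $e^{\ii\lambda s}s^{R_{\lambda\lambda}}(v_\lambda+O(s^{-1}))$ for each eigenvector $v_\lambda$ of $\Lambda$. The diagonal entries $R_{\lambda\lambda}$ are imaginary and do not depend on $m$. As $s\to+\infty$, each solution is asymptotic to a unique combination of these. Let $c^{(k)}$ be the coefficient vector of the $k$-th Frobenius solution, listed by decreasing $\lambda$. Let $Z_m$ be the matrix with $Z_mc^{(k)}=[m+k]c^{(k)}$. Then $[\nu_m(s)]=D(s)Z_mD(s)^{-1}+o(1)$, where $D(s)$ is diagonal, unitary and independent of $m$. It suffices to show that $Z_m-[m]q^{2\Lambda}$ is standard and independent of $m$. We may rescale the $v_\lambda$ by constants that do not depend on $m$.

\emph{Dimension two.} Drop the scalar $-\eta n^2$ from $R$, and put $\mu=2\eta m$ and $y=s/2$. In a suitable eigenbasis of $n$, equation \eqref{eq:ode} is $y\,dg_\pm/dy=\mp\mu g_\pm+\ii yg_\mp$. The solution for $k=1$ is given by Bessel functions:
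\[
g_+=\sqrt y\,J_{-\mu-1/2}(y),\qquad g_-=\ii\sqrt y\,J_{-\mu+1/2}(y).
\]
So $g_+\pm g_-\sim\sqrt{2/\pi}\,e^{\pm\ii(y+\pi\mu/2)}$. The solution for $k=-1$ is obtained by exchanging $g_+$ with $g_-$ and $\mu$ with $-\mu$. Up to scalars we get
\[
c^{(1)}=(q^{m/2},q^{-m/2}),\quad c^{(-1)}=(q^{-m/2},-q^{m/2}),\quad\text{so}\quad Z_m=\begin{pmatrix}q[m]&1\\1&q^{-1}[m]\end{pmatrix}.
\]
For $F+q^{-1}EK^{-1}$ the product of the two off-diagonal entries is also $1$.

\emph{Dimension three.} Put $r_\pm=-4\eta(1\pm m)$ and $r=-4\eta$. In a suitable eigenbasis of $n$, equation \eqref{eq:ode} is
\[
sg_\pm'=r_\pm g_\pm+\frac{\ii s}{\sqrt2}\,g_0,\qquad g_0'=\frac\ii{\sqrt2}(g_++g_-).
\]
For $k=0,2,-2$, the series $g_0=\sum_p\gamma_ps^p$ starts at $p_0=0$, $1+r_+$, $1+r_-$ respectively. Its coefficients satisfy
\[
\frac{\gamma_{p+2}}{\gamma_p}=-\frac{p+1-r}{(p+2)(p+1-r_+)(p+1-r_-)} .
\]
With $y=s/2$ we therefore have, up to a scalar,
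\[
g_0=y^{p_0}\sum_{j\ge0}\frac{(-1)^j\,\Gamma(b+j)\,y^{2j}}{\Gamma(b_0+j)\Gamma(b_++j)\Gamma(b_-+j)},
\]
where $b=(p_0+1-r)/2$, $b_0=(p_0+2)/2$ and $b_\pm=(p_0+1-r_\pm)/2$. One of $b_0,b_+,b_-$ equals $1$, so this is a ${}_1F_2$ series. By \cite[\S16.11]{DLMF}, its complete expansion as $y\to+\infty$ consists of an oscillating part and an algebraic part. Their leading terms are
\[
\frac{y^{r/2}}{\sqrt\pi}\cos\Big(2y+\frac{\pi r}4-\frac{\pi p_0}2\Big)\qquad\text{and}\qquad\frac{\Gamma(b)\Gamma(1-b)\,y^{r-1}}{\Gamma(b_0-b)\Gamma(b_+-b)\Gamma(b_--b)} .
\]
Here $b_0-b=\frac12-2\eta$ and $b_\pm-b=\pm2\eta m$. By the reflection formula, the algebraic term is a nonzero constant times $m\sin(2\pi\eta m)\,y^{r-1}/\sin(\pi b)$.

The two oscillating formal solutions have leading vectors $(1,\pm\sqrt2,1)$. The third has $(g_+,g_-)\sim s^r(1,-1)$, and the equation for $g_+$ gives $g_0\sim-4\sqrt2\,\ii\eta m\,s^{r-1}$. Thus for $m\ne0$, after rescaling the $v_\lambda$,
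\[
c^{(k)}=\Big(\ii e^{-\pi\ii p_0/2},\ \frac{\sin(2\pi\eta m)}{\sin(\pi b)},\ -\ii e^{\pi\ii p_0/2}\Big).
\]
Explicitly,
\[
c^{(\pm2)}=(q^{1\pm m},\ \pm1,\ q^{-1\mp m}),\qquad c^{(0)}=\ii\Big(1,\ -\frac{q^m-q^{-m}}{[2]},\ -1\Big).
\]
Use the identities $[m+2]-q^{\pm2}[m]=q^{\mp m}[2]$ and $[m+2]-[m]=q^{m+1}+q^{-m-1}$, and their images under $m\mapsto-m$. They show that
\[
Z_m=\begin{pmatrix}q^2[m]&q[2]&0\\1&[m]&1\\0&q^{-1}[2]&q^{-2}[m]\end{pmatrix}.
\]
The computation is valid for all real $m\ne0$, so the formula extends to $m=0$ by continuity. For $F+q^{-1}EK^{-1}$, with the weights in the order $-2,0,2$, the products of symmetric entries are also $q[2]$ and $q^{-1}[2]$. \qed

\subsection{Proof of Lemma \ref{lem:PBW}}\label{app:PBW}

Let $\mathfrak m\subset Y^\iota/hY^\iota$ be the graded Lie algebra generated by $\fk$ and $J^\iota(\fp)$. The map to $Y/hY$ gives a surjection $\mathfrak m\to\fc$ that is bijective in degrees $0$ and $1$. It suffices to prove that it is injective. Indeed, $U(\fc)$ then surjects onto $Y^\iota/hY^\iota$, and the composite map to $U(\g[u])$ is injective.

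Apply the counit to the second factor of $\YY$, reduce $\Psi$ modulo $h$, and conjugate by $\exp J^\iota(-x_0)$. By Lemma \ref{lem:H}, the elements $J^\iota(x)$, $x\in\h$, commute modulo $h$. So $B_i$ goes to $\exp(-\ad J^\iota(y))\,n_{\alpha_i}$, where $y$ is a point of the $i$-th wall. We obtain a Lie algebra homomorphism $\fo\to\mathfrak m/\mathfrak m_{\ge k}$ that lifts the map $f\mapsto f(e^u)$ to $\fc/\fc_{\ge k}$.

By Lemma \ref{lem:classical}(1), this homomorphism factors through some $\fd/\fd_{\ge k'}$ with $k'\ge k$. Its restriction to the first summand is a map $\psi:\fc\to\mathfrak m/\mathfrak m_{\ge k}$ that lifts the projection $\fc\to\fc/\fc_{\ge k}$. The map $\psi$ is filtered, because the $\fc_{\ge p}$ form the lower central series of $\fc_{\ge1}$. For $k\ge2$ its associated graded map is bijective in degrees $0$ and $1$, hence surjective. So $\dim\mathfrak m_p\le\dim\fc_p$ for all $p$. \qed

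\end{document}
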